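# The Leutwyler–Smilga law for strongly coupled staggered fermions, and uniqueness of dimer Gibbs measures in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the partition function of U(1) lattice gauge theory with staggered fermions at infinite coupling converges, in every dimension $d\ge3$, to the Bessel function predicted by chiral random matrix theory. The scale is the infinite-volume chiral condensate. The main step is a second theorem: the dimer model on $\mathbb Z^d$ has exactly one ergodic Gibbs measure for each interior mean current, and a unique measure of maximal entropy.

## 1. Results

Kanazawa and Kieburg [KK] solve a random matrix model interpolating between the GUE and the chiral GUE. One of their motivations is the three-dimensional staggered Dirac operator. Such applications rest on a hypothesis [LS, SV]: when chiral symmetry is broken, the Dirac spectrum at scale 1/volume is that of a random matrix, in units set by the chiral condensate.

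Its basic prediction concerns the average characteristic polynomial, that is, the one-flavour partition function. In [KK] this is the polynomial $q_N$, whose scaling limit is $\sinh z/z$ at the GUE end and $I_0(z)$ at the chiral end. We prove the prediction $I_0$ for a lattice gauge theory, with no large parameter other than the volume.

Let $\mathbb T=(\mathbb Z/L\mathbb Z)^d$, with $L\ge4$ even, and let $V=L^d$. Let the link variables $U_{x,i}$ be independent and Haar distributed on U(1). The staggered Dirac operator is
$$(D\psi)(x)=\sum_{i=1}^d(-1)^{x_1+\dots+x_{i-1}}\big(U_{x,i}\psi(x+\mathbf e_i)-\overline{U_{x-\mathbf e_i,i}}\,\psi(x-\mathbf e_i)\big).$$
In the permutation expansion of $\det(m+D)$, terms containing a cycle of length at least three have mean zero. Hence, as in [RW],
$$Z_L(m):=\mathbb E\det(m+D)=\sum_{\text{matchings of }\mathbb T}m^{\#\text{uncovered vertices}}.\tag{1}$$
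For odd $x$, the monomer correlation $g_{L,m}(x)$ is the same sum for $\mathbb T\setminus\{0,x\}$, divided by $Z_L(m)$.

**Theorem A.** *For each $d\ge3$ there is $\Sigma>0$ with the following properties.*

1. *As $L\to\infty$, locally uniformly in $z\in\mathbb C$,*
$$Z_L\big(z/(V\Sigma)\big)/Z_L(0)\longrightarrow I_0(z).$$
2. *As $L\to\infty$ and $m\downarrow0$, at arbitrary relative rates,*
$$\frac1V\,\partial_m\log Z_L(m)=(1+o(1))\,\Sigma\,\frac{I_1(mV\Sigma)}{I_0(mV\Sigma)}.$$
*In particular $\Sigma$ is the chiral condensate, obtained by taking first $L\to\infty$ and then $m\downarrow 0$.*
3. *The limit $g(x)$ of $g_{L,m}(x)$ as $L\to\infty$ and $m\to0$, with $m\ge 0$, exists. Moreover $g(x)\to\Sigma^2$ as $x\to\infty$ through odd sites.*

Let $\pm i\lambda_j$ be the eigenvalues of $D$. Comparing Taylor coefficients in part 1 gives the one-flavour Leutwyler–Smilga sum rules: in the measure weighted by $\det D$,
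$$\Big\langle\sum_{j_1<\dots<j_k}\ \prod_{l=1}^k(V\Sigma\lambda_{j_l})^{-2}\Big\rangle\longrightarrow\frac1{4^k(k!)^2}\qquad(k\ge1).$$
By Hurwitz's theorem, the Lee–Yang zeros of $Z_L$, multiplied by $V\Sigma$, converge to the zeros of $I_0$.

Now consider perfect matchings of $\mathbb Z^d$. "Invariant" and "ergodic" refer to translations by even vectors. The *mean current* $s(\mu)$ of an invariant measure is the expected position of the partner of the origin, so $|s(\mu)|_1\le1$.

**Theorem B.** *Let $d\ge2$ and $|s|_1<1$. There is exactly one ergodic Gibbs measure $\mu_s$ with mean current $s$. It is the unique entropy maximizer among invariant measures with that current. The measure $\mu_0$ is the unique measure of maximal entropy, and uniform perfect matchings of $\mathbb T$ converge locally to it.*

**Previous results.** Salmhofer and Seiler [SS] proved chiral symmetry breaking for (1) when $d\ge4$, and chiral long-range order for U($N$), $N\le4$, in those dimensions. Taggi [T] proved positivity of monomer correlations at $m=0$ for $d\ge3$; see his corrected version for $d=3$, and [KTW] for general weights. These results are bounds. To my knowledge, neither the limit law nor the sum rules had been proved.

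For $d=2$, Theorem B is due to Sheffield [S], and uniqueness of the measure of maximal entropy goes back to Burton and Pemantle [BP]. For $d=3$, Chandgotia, Sheffield and Wolfram [CSW] proved existence of entropy-maximizing ergodic Gibbs measures and strict concavity of the entropy, leaving uniqueness open. The uniqueness statements are new for every $d\ge3$.

Theorem A concerns the partition function. I do not prove convergence of eigenvalue correlation functions, or treat non-abelian groups or finite coupling.

**Method and credit.** We superpose two matchings and exchange their colours along infinite paths, following [S, CSW]. The main new observation is that, by unique factorization of polynomials, the uncoloured superposition determines the unordered pair of pure states. This forces two distinct states to differ along exactly one infinite path, which we then rule out.

The use of Hall obstructions as minimal surfaces in Section 3 comes from [CSW]. Lemma 6 is a form of the disjointness of K-extensions from zero-entropy systems [GTW]. The arc reversal in Section 5 is adapted from [KRS]. Section 6 uses the infrared method of [FSS, SS]; a sharpened infrared bound is also how [T] treats $d=3$.

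## 2. Notation and standard facts

Write edges as $e=(a,b)$, with $a$ even and $b$ odd, and put $\vec e=b-a$. Let $(-1)^v$ denote the parity of a vertex. Let $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$, and let $E_n$ be the set of edges inside it. For a function $y$ on edges, put
$$y(v)=\sum_{e\ni v}y_e,\qquad j_y(a)=\sum_{e\ni a}y_e\vec e.$$
A *fractional perfect matching* has $y\ge0$ and $y(v)=1$ for all $v$. We identify matchings with their indicators and write $\Omega$ for the set of perfect matchings.

A *finite modification* changes finitely many edges. A measure on $\Omega^k$ is *Gibbs* if, for every $n$, given the configuration off $E_n$, all completions are equally likely. We use the following facts [G, R].

**(F1)** Products of Gibbs measures are Gibbs. A measurable injection that sends each configuration in its domain to a finite modification preserves every Gibbs measure. Thus, if an event holds almost surely, then almost surely it holds for all finite modifications.

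**(F2)** Let $\kappa_n^\tau$ be uniform on the perfect matchings equal to $\tau$ off $E_n$. Under a Gibbs measure, $\kappa^\tau=\lim_n\kappa_n^\tau$ exists almost surely and is the conditional law given the tail $\sigma$-field. It is unchanged by finite modifications. For a Gibbs pair $(\tau_1,\tau_2)$, the conditional law given the tail is $\kappa^{\tau_1}\otimes\kappa^{\tau_2}$.

**(F3)** The entropy $h(\mu)=\lim H(\tau|_{E_n})/|\Lambda_n|$ is upper semicontinuous and is the average of the entropies of the ergodic components. For $\beta\in\mathbb R^d$, call an invariant maximizer of $h+\beta\cdot s$ a *$\beta$-state*. These exist, and their ergodic components are $\beta$-states. By the Lanford–Ruelle theorem for shifts of finite type they are Gibbs, since finite modifications preserve the sum of the vectors $\vec e$. Likewise, invariant measures on $\Omega^2$ maximizing $h+\beta\cdot(s_1+s_2)$ are Gibbs.

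**(F4)** For a bounded stationary field $(G_a)$ on even sites, the averages over $\Lambda_n$ converge almost surely. The limit $\overline G$ is the conditional expectation of $G_0$ given the invariant $\sigma$-field. That $\sigma$-field is contained in the tail, up to null sets.

## 3. Patching

Call an edge function $y$ *$s$-flat* along an infinite set $\mathcal N\subset\mathbb N$ if, for every rational box $B\subset\mathbb R^d$,
$$n^{-d}\sum_{a\in nB,\ a\text{ even}}(j_y(a)-s)\to0\qquad(n\in\mathcal N).$$
A sample from an ergodic measure with current $s$ is almost surely $s$-flat along $\mathbb N$.

**Lemma 1.** *Let $d\ge2$, $|s|_1<1$, $0<\delta<1$ and $n'=\lfloor(1-\delta)n\rfloor$. Let $\tau$ be a matching missing finitely many vertices, equally many of each parity. Let $y$ be a fractional perfect matching. Suppose both are $s$-flat along $\mathcal N$. Then, for all large $n\in\mathcal N$, some fractional perfect matching equals $y$ on $E_{n'}$ and $\tau$ off $E_n$.*

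*Proof.* Write $s$ as a convex combination of the $2d$ unit vectors with positive coefficients. Give $e$ the coefficient $c_e$ of $\vec e$. Then $c$ is a fractional perfect matching with $j_c=s$ and $\min c_e>0$.

*The obstruction.* Put $E^*=E_n\setminus E_{n'}$. Consider the functions $x\ge0$ with the prescribed values off $E^*$, with $x(v)\le1$ everywhere, and with $x(v)=1$ outside $\Lambda_{n'+1}$. One exists for large $n$: take $\tau$ on the edges of $E^*$ not meeting $\Lambda_{n'}$, and zero on the others. Choose $x$ maximizing $\sum_{E^*}x_e$.

Suppose that, for infinitely many $n\in\mathcal N$, some vertex has $x(v)<1$. Since $\sum_v(-1)^v(1-x(v))=\sum_v(-1)^v(1-\tau(v))=0$, some even vertex does. Let $R$ be the set reachable from it in $E^*$, moving from even to odd along any edge, and from odd to even along edges with $x_e>0$. Every odd vertex of $R$ has $x(v)=1$, since otherwise we could augment $x$ along a path.

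Let $\partial R$ be the set of edges of $E^*$ with exactly one end in $R$. Each has its odd end in $R$ and has $x_e=0$. With $\operatorname{dem}(v)=1-\sum_{e\ni v,\,e\notin E^*}x_e$, it follows that
$$\sum_{v\in R}(-1)^v\operatorname{dem}(v)>0.$$

Let $\varphi_1,\varphi_2,\varphi_3\ge0$ be smooth functions on $\mathbb R^d$ with sum one, evaluated at $v/n$. Assume $\varphi_1=1$ near $\{|u|_\infty\ge1\}$ and $\varphi_2=1$ near $\{|u|_\infty\le1-\delta\}$. On their respective supports, $\operatorname{dem}(v)$ is the sum of $\tau$, $y$ or $c$ over the edges of $E^*$ at $v$. Sum by edges, and discard the nonpositive contributions of $\tau$ and $y$ on $\partial R$. This gives
$$\sum_{(a,b)\in\partial R}c_{ab}\,\varphi_3(b)<\sum_{e\subset R}\big[(\tau_e-c_e)\,d\varphi_1(e)+(y_e-c_e)\,d\varphi_2(e)\big],\tag{2}$$
where $d\varphi(a,b)=\varphi(a)-\varphi(b)$.

*Area estimates.* Let $K_r\subset\Lambda_n\setminus\Lambda_{n'+1}$ be a cube of radius $r$, and let $p(r)$ count the edges of $\partial R$ inside it. Sum $(-1)^v(x(v)-c(v))=0$ over $R\cap K_r$. Each such edge contributes $c_e$, and the only other contributions come from edges leaving $K_r$. So $p(r)$ is at most a constant times the number of vertices of $R$ in the outer layer of $K_r$. The same holds for $R^c$. In particular,
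$$p(r)\le Cr^{d-1}.\tag{3}$$

Suppose the cubes are centred at an endpoint of an edge of $\partial R$, and put $N(r)=|R\cap K_r|$. The isoperimetric inequality gives
$$N(r)^{1-1/d}\le C(N(r)-N(r-1)).$$
Hence $N(r)\ge r^d/C$, and likewise for $R^c$. The Poincaré inequality
$$\sum_{K_r}\big|1_R-\operatorname{avg}_{K_r}1_R\big|\le Cr\,p(r)\tag{4}$$
then gives, for such cubes,
$$p(r)\ge r^{d-1}/C.\tag{5}$$

*Conclusion.* Where $d\varphi_i\ne0$, an edge lies in $R$ exactly when its even end does. The first term on the right of (2) is therefore
$$-\frac1n\sum_{a\text{ even}}1_R(a)\,\nabla\varphi_1(a/n)\cdot(j_\tau(a)-s)+O(n^{d-2}).$$
Tile the support of the gradient by cubes of side $\eta n$, with $\eta$ small and rational. Replace $1_R$ and $\nabla\varphi_1$ by their averages on each cube. By (3), these cubes together contain $O(n^{d-1})$ edges of $\partial R$, uniformly in $\eta$. By (4), the replacement costs $O(\eta n^{d-1})$. What remains is $o(n^{d-1})$ by flatness. The second term is identical, so the right side of (2) is $o(n^{d-1})$.

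Let $W$ be the closed middle third of the shell $\{1-\delta<|u|_\infty<1\}$. Choose $\varphi_3=1$ near $W$. By (2) and (5), no edge of $\partial R$ meets $nW$ for large $n$. Since $nW\cap\mathbb Z^d$ is connected, it lies in $R$ or in $R^c$.

Now choose a second partition, with $\varphi_3=0$ and gradients supported in the interior of $W$. The right side of (2) either vanishes term by term or equals
$$\sum_e(y_e-\tau_e)\,d\varphi_2(e)=\sum_v(-1)^v\varphi_2(v)(1-\tau(v))=0.$$
Thus (2) reads $0<0$, a contradiction. ∎

By Birkhoff's theorem on doubly stochastic matrices, the fractional matching in Lemma 1 is a convex combination of perfect matchings equal to $\tau$ off $E_n$.

**Corollary 2.** *Let $\mu$ be ergodic with $|s(\mu)|_1<1$.*

(a) *Almost surely, every edge belongs to some finite modification of $\tau$ in $\Omega$.*

(b) *If $\mu$ is Gibbs and $\mu'$ is ergodic with the same current, then $h(\mu)\ge h(\mu')$.*

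*Proof.* For (a), take $y=c$.

For (b), let $S_n(\tau)$ be the set of restrictions to $E_{n'}$ of perfect matchings equal to $\tau$ off $E_n$. Taking $y$ from $\mu'$ shows that $\mu'(S_n(\tau))\to1$ for almost every $\tau$. Hence $\liminf|\Lambda_{n'}|^{-1}\log|S_n(\tau)|\ge h(\mu')$. The Gibbs property gives $H(\tau|_{E_n})\ge\mathbb E\log|S_n(\tau)|$. Apply Fatou's lemma and let $\delta\to0$. ∎

## 4. Recolouring

Let $\mu_1,\mu_2$ be ergodic $\beta$-states, and let $\tau=(\tau_1,\tau_2)$ have law $\mathbb P=\mu_1\otimes\mu_2$. The multigraph $\omega=\tau_1+\tau_2$ consists of doubled edges, cycles and bi-infinite paths.

Orient $\tau_1$ from even to odd and $\tau_2$ from odd to even. Splitting $\omega$ into two matchings is the same as orienting its cycles and paths. A *ray* is an end of an infinite path, taken up to finite initial segments.

A *recolouring* $\sigma=(\sigma_1,\sigma_2)$ is obtained by giving each component $\gamma$ a random sign $\xi_\gamma$ and reversing those with sign $-1$. We require that $(\tau,\xi)$ have an invariant law. We also require that, given $\tau$ and the signs of the infinite paths, the other signs be independent and fair. In the *fair recolouring*, all signs are independent and fair. Quantities attached to components are also regarded as fields on even sites.

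**Lemma 3.** *The law of every recolouring is Gibbs, and its marginals are $\beta$-states.*

*Proof.* Let $k_n$ count the cycles inside $\Lambda_n$. Only $O(n^{d-1})$ components cross the boundary of $\Lambda_n$, so
$$H(\tau|_{E_n})-O(n^{d-1})\le H(\omega|_{E_n})+\mathbb Ek_n\log2\le H(\sigma|_{E_n}).$$
The total current depends only on $\omega$. By subadditivity of entropy, $\mathbb P$ maximizes $h+\beta\cdot(s_1+s_2)$. Hence so does the law of $\sigma$. Apply (F3), and subadditivity again for the marginals. ∎

**Lemma 4.** *Let $(G_a)$ be a bounded translation-covariant function of $\tau$. Almost surely, on each infinite path $\gamma$, the averages of $G$ along the two rays converge to the same limit $t_G(\gamma)$. On finite components let $t_G$ be the ordinary average. For every recolouring, $\overline{\xi G}=\overline{\xi t_G}$. Each component has a density $\rho(\gamma)$, and for the fair recolouring*
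$$\overline{\xi G}=\sum_\gamma\xi_\gamma\,\rho(\gamma)\,t_G(\gamma).\tag{6}$$

*Proof.* Sending each even vertex to the next even vertex of its component is a covariant bijection. By mass transport, moving the origin in this way preserves the law of $(\tau,\xi)$. The ergodic theorem for this invertible map gives $t_G$.

For any translation-invariant event $A$, the variable $1_A\xi_0$ is unchanged by the map. So $\mathbb E[1_A\xi_0G_0]=\mathbb E[1_A\xi_0t_G(0)]$, and (F4) gives $\overline{\xi G}=\overline{\xi t_G}$.

Let $\rho_n(\gamma)$ be the fraction of the even sites of $\Lambda_n$ lying on $\gamma$. For fair signs and almost every $\tau$, the sums $\sum\xi_\gamma\rho_n(\gamma)$ converge almost surely and boundedly. By orthogonality, $\rho_n$ converges in $\ell^2$. This gives $\rho$ and (6). ∎

**Lemma 5.** *The set of currents of ergodic $\beta$-states is closed under midpoints.*

*Proof.* Take $G_a=j_{\tau_1}(a)-j_{\tau_2}(a)$. Then $t_G$ vanishes on finite components, and on an infinite path it is the asymptotic velocity. A path of nonzero velocity has $O(n)$ vertices in $\Lambda_n$, hence density zero. So (6) gives $\overline{\xi G}=0$.

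Both layers of the fair recolouring therefore have empirical current $(s(\mu_1)+s(\mu_2))/2$ almost surely. Take an ergodic component of either marginal. ∎

**Lemma 6.** *Let $\sigma$ have an invariant Gibbs law on $\Omega^2$, and let $\omega=\sigma_1+\sigma_2$. The conditional laws of $\omega$ given the two tails $\mathcal T_\omega\subset\mathcal T_\sigma$ coincide.*

*Proof.* Let $X$ be the restriction of $\omega$ to a finite set of edges. It suffices to prove $H(X|\mathcal T_\omega)\le H(X|\mathcal T_\sigma)$.

Choose $r$ so that the set lies in $E_r$. Pack $M\asymp(n/r)^d$ disjoint even translates of $\Lambda_r$ into $\Lambda_n$, and let $X_i$ be the corresponding translates of $X$. Let $Y$ be the restriction of $\sigma$ to the edges leaving $\Lambda_n$. The chain rule gives
$$M\,H(X\mid\omega\text{ off }E_r)\le H(X_1,\dots,X_M)\le H(Y)+\sum_iH(X_i|Y).$$
By the Gibbs property, $H(X_i|Y)=H(X_i\mid\sigma\text{ off }E_n)\le H(X|\mathcal T_\sigma)$. Also $H(Y)=O(n^{d-1})$. Divide by $M$, let $n\to\infty$, and then let $r\to\infty$. ∎

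## 5. Uniqueness

**Proposition 7.** *If $\mu_1,\mu_2$ are ergodic $\beta$-states and $|s(\mu_1)|_1<1$, then $\mu_1=\mu_2$.*

Suppose they differ. They are then singular on the tail, so $\kappa^{\tau_1}\ne\kappa^{\tau_2}$ almost surely. Write $\kappa[F]$ for the $\kappa$-probability that all edges of $F$ are present.

### Step 1. Recolouring can only exchange the two states

We show that for every recolouring, almost surely,
$$(\kappa^{\sigma_1},\kappa^{\sigma_2})=(\kappa^{\tau_1},\kappa^{\tau_2})\quad\text{or}\quad(\kappa^{\tau_2},\kappa^{\tau_1}).\tag{7}$$

First, $\kappa^{\tau_1}[e]>0$ for every edge $e$. Indeed, on the tail event $\{\kappa^{\tau_1}[e]=0\}$, the edge is almost surely absent. Hence $\kappa_n^{\tau_1}[e]=0$ almost surely there, for all $n$. By Corollary 2(a), this event is null.

For a measure $\kappa$ on $\Omega$, put
$$f_\kappa(w)=\int\prod_{e\in E_r\cap\pi}w_e\;\kappa(d\pi).$$
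This polynomial has degree at most one in each variable, and $f_\kappa(1,\dots,1)=1$.

The polynomial $f=f_{\kappa^{\tau_1}}$ depends on every variable, and it is irreducible. To see this, suppose $f=f'f''$ with nonconstant factors. Their sets of variables partition $E_r$. By connectedness, some adjacent edges $e',e''$ belong to different factors. Then $\partial_{e'}\partial_{e''}f\ne0$, although no matching contains both edges.

By (F2) and Lemmas 3 and 6,
$$f_{\kappa^{\sigma_1}}f_{\kappa^{\sigma_2}}=\mathbb E\Big[\prod_{e\in E_r}w_e^{\omega_e}\,\Big|\,\mathcal T_\omega\Big]=f_{\kappa^{\tau_1}}f_{\kappa^{\tau_2}}.$$
So $f$ divides one factor on the left. By degrees and normalization it equals that factor, and the remaining factors agree. The same alternative holds for infinitely many $r$, which proves (7).

Put $\chi=1$ in the first case of (7) and $\chi=-1$ in the second.

### Step 2. One infinite path carries the difference

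Enumerate as $(F_k,e_k)_{k\ge1}$ the pairs consisting of a finite edge set $F_k$ and an edge $e_k\notin F_k$ at the origin. For even $a$, abbreviate $F=F_k+a$ and $e=e_k+a$, and define
$$\Delta_{k,a}=\kappa^{\tau_1}[F\cup e]\,\kappa^{\tau_2}[F]-\kappa^{\tau_1}[F]\,\kappa^{\tau_2}[F\cup e],$$
$$J_a(\tau)=\sum_k2^{-k}\Delta_{k,a}\,1_{F\subset\tau_1\cap\tau_2}\,(1_{e\in\tau_1}-1_{e\in\tau_2}),\qquad Q_a(\tau)=\sum_k2^{-k}\Delta_{k,a}^2.$$
For any invariant Gibbs pair, the conditional expectation of $J_a$ given the tail is $Q_a$. Thus $\overline J=\overline Q$ by (F4).

A minimal edge set on which $\kappa^{\tau_1}[\cdot]$ and $\kappa^{\tau_2}[\cdot]$ differ gives some $\Delta_{k,a}\ne0$. So almost surely some $Q_a$ is positive, and therefore $\overline{Q(\tau)}>0$ almost surely.

By (7), $Q_a(\sigma)=Q_a(\tau)$ and $J_a(\sigma)=\chi\,\xi_aJ_a(\tau)$. Consequently every recolouring satisfies
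$$\big|\overline{\xi J(\tau)}\big|=\overline{Q(\tau)}>0.\tag{8}$$

Apply this to the fair recolouring and use (6). A sum with independent fair signs has constant positive modulus only if exactly one coefficient is nonzero, as one sees by squaring. So exactly one component $\gamma_*$ has $\rho\,t_J\ne0$. It is infinite, and $|\rho\,t_J|(\gamma_*)=\overline Q$.

Next keep the fair signs on $\gamma_*$ and on finite components. Give every other infinite path the sign of its $t_J$, or $+1$ if $t_J=0$. By Lemma 4, $\overline{\xi J}=\pm\overline Q+Y$, where the sign is fair. Here $Y$ is the spatial average of the field equal to $|t_J|$ on those other paths and zero elsewhere. Equation (8) forces $Y=0$, so that field vanishes almost surely.

Call a ray *marked* if the averages of $J$ along it have a nonzero limit. We have shown that the marked rays are exactly the two rays of $\gamma_*$.

### Step 3. There is no other infinite path

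We first claim that, almost surely:

> (∗) In every 2-regular finite modification $\omega'$ of $\omega$, the two marked rays lie on the same path.

The fair recolouring $\sigma$ has the same marked rays as $\tau$. A finite modification of $\sigma$ leaves each $\Delta_{k,a}$ unchanged, so it changes $J_a$ by an amount tending to zero as $a\to\infty$. It therefore preserves the marks. By (F1), almost surely every finite modification of $\sigma$ keeps the marked rays on one path.

Now $\omega$ and $\omega'$ define two pairings of the finitely many affected rays. The union of two pairings consists of even cycles. We can thus label those rays "in" and "out" consistently with both. Given $\tau$, the recolouring $\sigma$ has these orientations with positive probability. When it does, $\omega'$ is the superposition of a finite modification of $\sigma$. There are countably many $\omega'$, so (∗) follows.

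Suppose there is a second infinite path. Choose $\omega'$ minimizing the graph distance from its marked path to its other infinite paths. Let $e$ be the first edge of a shortest lattice path realizing that distance.

Form a directed graph on the components of $\omega'$. Each lattice edge between different components gives an arc from its even end to its odd end. We check that $e$ lies on a simple directed cycle.

By Corollary 2(a), some 2-regular finite modification $\omega''$ of $\omega$ contains $e$. The function $\omega''-\omega'$ has finite support and zero vertex sums. Orient its positive edges from even to odd and its negative edges from odd to even. This is a circulation, so it contains a directed cycle through $e$. Negative edges lie within components of $\omega'$. Contracting components gives a closed directed walk through $e$, from which we extract a simple cycle through $e$.

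This cycle enters each of its components at an odd vertex and leaves at an even vertex. In each of these components, delete a finite arc joining the two vertices. The arc has an even number of interior vertices; cover them by doubled edges. Then add the edges of the directed cycle. The result is again a 2-regular finite modification.

If the directed cycle visits another infinite path, a marked ray is now joined to an unmarked one, contrary to (∗). Otherwise the marked path now contains $e$, and the other infinite paths are unchanged, contrary to minimality.

Hence $\omega$ almost surely has exactly one infinite path, which we call $\gamma$.

### Step 4. A single infinite path is impossible

The idea is that reversing a long arc of $\gamma$ changes the phase of both layers in the same region. The layers are independent, so this region must be almost deterministic, which leads to a contradiction.

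*Arc reversal.* Fix disjoint edges $e=(a,b)$ and $e'=(a',b')$. Among pairs with exactly one infinite path, define two events:

- $\mathcal U$: both edges lie on $\gamma$, with $e$ before $e'$.
- $\mathcal U^\circ$: both lie on one finite cycle, and $e\in\tau_1$.

On either event, let $\Gamma$ be the oriented arc from $e$ to $e'$, excluding these two edges. Define $\Phi\tau$ by deleting $e,e'$ and reversing $\Gamma$. Then $a,b$ become sinks and $a',b'$ become sources.

Let $\mathcal M$ be the set of pairs whose first matching misses exactly $a,b'$, whose second misses exactly $b,a'$, and whose union has exactly one incoming and one outgoing ray. Then $\Phi:\mathcal U\cup\mathcal U^\circ\to\mathcal M$ is a bijection.

To invert it, follow the paths from the two sources. At most one goes to infinity. If one does, restore $e,e'$ and reverse the other; this gives the unique preimage, in $\mathcal U$. If neither does, restoring $e,e'$ creates a cycle. Exactly one of its two orientations has $e\in\tau_1$, and this gives the unique preimage, in $\mathcal U^\circ$.

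*An exchange map.* Take independent pairs $(\tau_1,\tau_2)$ and $(\tau_3,\tau_4)$ with law $\mathbb P$. On $\mathcal U\times\mathcal U$, apply $\Phi$ to both, obtaining $(\tau_1',\tau_2')$ and $(\tau_3',\tau_4')$.

The pairs $(\tau_1,\tau_4)$ and $(\tau_3,\tau_2)$ also have law $\mathbb P$. By Step 3, $(\tau_1',\tau_4')$ and $(\tau_3',\tau_2')$ therefore lie in $\mathcal M$ almost surely. Put
$$(\hat\tau_1,\hat\tau_4)=\Phi^{-1}(\tau_1',\tau_4'),\qquad(\hat\tau_3,\hat\tau_2)=\Phi^{-1}(\tau_3',\tau_2').$$
The map $(\tau_i)\mapsto(\hat\tau_i)$ is injective and makes finite modifications. It preserves measure by (F1).

*Good sites.* Let $\tau^*$ be $\tau$ with all of $\gamma$ reversed. It has law $\mu_2\otimes\mu_1$. Indeed, reversing all cycles inside $\Lambda_n$ preserves $\mathbb P$; let $n\to\infty$ and exchange the layers.

Fix $0<\varepsilon<1/144$. Choose $r$ and an event $\mathcal G$ depending on $E_r$ such that
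$$\mu_1(\mathcal G)>1-\varepsilon,\qquad\mu_2(\mathcal G)<\varepsilon,\qquad\mathbb P(\gamma\cap\Lambda_r=\emptyset)<\varepsilon.$$
Call the origin *good* if:

- $\gamma$ meets $\Lambda_r$;
- the smallest arc of $\gamma$ containing $\gamma\cap\Lambda_{r+2}$ lies in $\Lambda_\ell$;
- $\tau_1,\tau_2^*\in\mathcal G$ and $\tau_2,\tau_1^*\notin\mathcal G$.

Fix $\ell\ge r+2$ so large that the origin is bad with probability at most $6\varepsilon$. Define goodness at an even site $z$, and the event $\mathcal G_z$, by translation.

Let $X$ be the set of even $z$ for which $z+\Lambda_\ell$ avoids $e\cup e'$. Take $e,e'$ so far apart that $\mathbb P(\mathcal U^\circ)\le\varepsilon$ and $X$ is connected by steps of graph length two. This is possible because $d\ge2$. Put
$$\psi(z)=\mathbb P(\mathcal U,\ \Gamma\text{ meets }z+\Lambda_r).$$

On $\mathcal U$, if $z\in X$ is good, then $\Gamma$ contains all or none of $\gamma\cap(z+\Lambda_{r+2})$. It follows that neighbouring sites of $X$ satisfy
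$$|\psi(z)-\psi(z')|\le12\varepsilon.\tag{9}$$
In the "all" case, $\Phi\tau=\tau^*$ on $z+E_r$, so only its second layer lies in $\mathcal G_z$. In the "none" case, $\Phi\tau=\tau$ there, so only its first layer does.

Suppose $z$ is good for both pairs, the first pair is in the "none" case, and the second is in the "all" case. Then both $\tau_1'$ and $\tau_4'$ lie in $\mathcal G_z$. So either $(\hat\tau_1,\hat\tau_4)\in\mathcal U^\circ$, or $z$ is bad for that pair. Measure preservation gives
$$(\psi(z)-6\varepsilon)_+\,(\mathbb P(\mathcal U)-\psi(z)-6\varepsilon)_+\le7\varepsilon.$$
Hence $\psi(z)(\mathbb P(\mathcal U)-\psi(z))\le13\varepsilon$.

Thus $\psi$ avoids the interval $(4\sqrt\varepsilon,\ \mathbb P(\mathcal U)-4\sqrt\varepsilon)$ on $X$. Since $\Gamma$ is finite, $\psi(z)\to0$ as $z\to\infty$. If $\mathbb P(\mathcal U)>9\sqrt\varepsilon$, then (9) prevents $\psi$ from crossing that interval. In all cases,
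$$\psi(z)\le9\sqrt\varepsilon\qquad(z\in X).\tag{10}$$

Finally, choose an edge lying on $\gamma$ with probability $p>0$. Take $M=\lceil3/p\rceil$ even translates of it, mutually far apart. By (10), any three lie on $\gamma$ in a given order with probability at most $9\sqrt\varepsilon$. The expected number on $\gamma$ therefore satisfies
$$3\le Mp\le2+9M^4\sqrt\varepsilon.$$
Since $M$ does not depend on $\varepsilon$, this is a contradiction. Proposition 7 is proved. ∎

### Proof of Theorem B

The function $\operatorname{ent}(s)=\max\{h(\mu):s(\mu)=s\}$ is concave on $\{|s|_1\le1\}$. For interior $s$, a supporting hyperplane gives $\beta$ such that all maximizers at $s$ are $\beta$-states.

By ergodic decomposition, $s$ lies in the closed convex hull of the currents of ergodic $\beta$-states. By Lemma 5 it is a limit of such currents, so one of them is interior. By Proposition 7 there is only one ergodic $\beta$-state, hence only one $\beta$-state. Call it $\mu_s$. It is ergodic and Gibbs, and it is the unique maximizer at $s$.

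By Corollary 2(b), every ergodic Gibbs measure with current $s$ is a maximizer, so it equals $\mu_s$. Since $\operatorname{ent}$ is even, we may take $\beta=0$ when $s=0$. Convergence on the torus is Lemma 8 below. ∎

## 6. The Leutwyler–Smilga law

Unless stated otherwise, limits in this section are taken along an arbitrary sequence with $L\to\infty$, $m\to0$ and $0\le m\le1$.

### Reflection positivity

For $S\subset\mathbb T$, let $W_S$ be the measure on matchings of $\mathbb T\setminus S$ with weights $m^{\#\text{uncovered}}/Z_L(m)$. Write $|W_S|$ for its total mass.

Let $\theta$ be a reflection in coordinate planes bisecting edges, exchanging the halves $\mathbb T_\pm$. Let $S_\pm\subset\mathbb T_\pm$, and let the events $A_\pm$ depend on edges inside $\mathbb T_\pm$. Fixing the crossing dimers and applying Cauchy–Schwarz gives
$$W_{S_+\cup S_-}(A_+\cap A_-)^2\le\prod_\pm W_{S_\pm\cup\theta S_\pm}(A_\pm\cap\theta A_\pm).\tag{11}$$

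We also use a standard maximum principle. Let $F$ be a continuous function of fields $\vartheta$ on $\mathbb T$ with values in a compact set. Suppose that, for every reflection,
$$|F(\vartheta)|^2\le|F(\vartheta^+)F(\vartheta^-)|,$$
where $\vartheta^\pm$ are the symmetric extensions of the two halves. Then $|F|$ is maximized at a constant field. Indeed, choose a maximizer with the fewest edges across which it changes. If there is such an edge, reflect across it. Both $\vartheta^\pm$ are maximizers, and one has fewer such edges.

Applied to indicators of sets, this gives
$$|W_S|\le\max(1,1/Z_L(m))=1.\tag{12}$$

### Local limits

**Lemma 8.** *For $d\ge2$, $W_\emptyset$ converges locally to $\mu_0$.*

*Proof.* By (12), a vertex is uncovered with probability at most $m$. So every subsequential limit is an invariant measure on $\Omega$.

Restricting a perfect matching of $\mathbb Z^d$ to a box of side $L$ gives a perfect matching of $\mathbb T\setminus S$, with $S$ contained in the boundary of the box. By (12) at $m=0$, there are at most $2^{2dL^{d-1}}Z_L(0)$ such restrictions. Hence $\log Z_L(0)\ge Vh(\mu_0)-o(V)$.

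Every atom of $W_\emptyset$ has mass at most $1/Z_L(0)$, so its entropy is at least $\log Z_L(0)$. By subadditivity over boxes, every subsequential limit has entropy at least $h(\mu_0)$. It therefore equals $\mu_0$. ∎

**Lemma 9.** *For each odd $x$, $g_{L,m}(x)$ has a limit $g(x)$ independent of the sequence.*

*Proof.* Let $W$ be a subsequential weak limit of $W_{\{0,x\}}$. By compactness, its mass is the corresponding limit of $g_{L,m}(x)$. By (12), it is carried by perfect matchings of $\mathbb Z^d\setminus\{0,x\}$.

Let $A$ be a local event in a coordinate half-space containing neither $0$ nor $x$. Then (11) and Lemma 8 give $W(A)\le\mu_0(A)^{1/2}$.

If a closed box $B$ avoids the origin, then $nB$ lies deep inside such a half-space for large $n$. The averages defining $0$-flatness on $B$ therefore tend to zero in $W$-measure. Removing an arbitrarily small cube around the origin extends this to all boxes. So, along a subsequence of scales, $W$-almost every matching is $0$-flat. By Lemma 1 with $y\equiv1/(2d)$, it differs from a perfect matching on finitely many edges.

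For $n>|x|_\infty$, let $A_n$ be the set of vertices of $\Lambda_n$ not matched to the outside. Let $z_m(A)$ be the sum (1) for the subgraph induced by $A$. Put $C_n=\{z_0(A_n)>0\}$. We have just shown that $W(C_n)$ increases to $|W|$. Summing first over the edges in $E_n$ gives
$$W_{\{0,x\}}(C_n)=\int_{C_n}\frac{z_m(A_n\setminus\{0,x\})}{z_m(A_n)}\,dW_\emptyset.$$
For fixed $n$ the integrand is local, and its denominator is at least one. By Lemma 8,
$$|W|=\lim_{n\to\infty}\int\frac{z_0(A_n\setminus\{0,x\})}{z_0(A_n)}\,d\mu_0.$$
This does not depend on the sequence. ∎

### The infrared bound

Extend $g_{L,m}$ by zero to even sites, and let $\hat g$ be its Fourier transform. Let $\bar g_{L,m}$ be its average over odd sites. Put
$$q=g_{L,m}(\mathbf e_1),\qquad c(p)=\frac1d\sum_i\cos p_i,\qquad\boldsymbol\pi=(\pi,\dots,\pi).$$
The number $q$ is the probability of an edge, so $q\to1/(2d)$.

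**Lemma 10.** *For $p\ne0$,*
$$\hat g(p)\le\frac{1-2q}{2d\,(1-c(p))}.$$

*Proof.* Take commuting variables $\phi_x$ with $\phi_x^2=0$, and let $[P]$ be the coefficient of $\prod_x\phi_x$ in $P$. Put
$$\langle P\rangle=Z_L(m)^{-1}\Big[P\,e^{m\sum\phi_x}\prod_{x\sim y}(1+\phi_x\phi_y)\Big],$$
where the product is over edges. Then $\langle\prod_{x\in S}\phi_x\rangle=|W_S|$.

Make either choice $u_x=\phi_x$ or $u_x=i(-1)^x\phi_x$. In both cases $u_xu_y=\phi_x\phi_y$ on edges. Since $\theta$ reverses parity, the antilinear map $\phi_x\mapsto\phi_{\theta x}$ sends $u_x$ to $u_{\theta x}$.

Let $w_x$ be the vector $(1,u_x)$ rotated through a real angle $\vartheta_x$. Using the bilinear dot product, set
$$F(\vartheta)=\Big[e^{m\sum\phi_x}\prod_{x\sim y}w_x\cdot w_y\Big].$$
Expanding the dot products on crossing edges writes $F$ as a Hermitian inner product of two vectors. They are given by the same function of $\vartheta|_{\mathbb T_+}$ and of $\vartheta\circ\theta|_{\mathbb T_+}$. Cauchy–Schwarz and the maximum principle give $|F(\vartheta)|\le F(0)=Z_L(m)$.

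With $\alpha_{xy}=\vartheta_x-\vartheta_y$, nilpotency gives
$$w_x\cdot w_y=(1+\phi_x\phi_y)\big(\cos\alpha_{xy}-(u_x-u_y)\sin\alpha_{xy}\big).$$
Expand $\operatorname{Re}F$ to second order at zero, using $\langle(u_x-u_y)^2\rangle=-2q$ on edges. We obtain
$$\Big\langle\Big(\sum_{x\sim y}\alpha_{xy}(u_x-u_y)\Big)^2\Big\rangle\le(1-2q)\sum_{x\sim y}\alpha_{xy}^2.$$
The average of $\langle u_xu_y\rangle$ over the two choices of $u$ is $g_{L,m}(x-y)$. Average the two inequalities and take Fourier transforms. The Laplacian has symbol $2d(1-c(p))$, which gives the claim. ∎

### Proof of Theorem A

Let $d\ge3$.

*Part 3.* Since $\hat g(p+\boldsymbol\pi)=-\hat g(p)$, for odd $x$ we have
$$g_{L,m}(x)=\bar g_{L,m}+\frac1V\sum_{p\ne0,\boldsymbol\pi}\hat g(p)e^{ip\cdot x}.\tag{13}$$
Lemma 10 gives $|\hat g(p)|\le1/(1-|c(p)|)$ in this sum. This bound is integrable for $d\ge3$, and its Riemann sums converge.

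Every subsequential limit of the sum in (13) is therefore the Fourier transform of an integrable function. It tends to zero as $x\to\infty$, by the Riemann–Lebesgue lemma. By Lemma 9, every subsequential limit of $\bar g_{L,m}$ then equals $\lim_{x\to\infty}g(x)$. Call this number $\Sigma^2$. This proves part 3, together with
$$\bar g_{L,m}\to\Sigma^2.\tag{14}$$

*Positivity.* Average (13) over the neighbours of the origin, and pair $p$ with $p+\boldsymbol\pi$. With integrals taken against normalized measure on $[-\pi,\pi]^d$, Lemma 10 yields
$$2d\,\Sigma^2\ge1-\Big(1-\frac1d\Big)\int\frac{c+|c|}{1-c}.$$
Let $r_d$ be the expected number of returns of simple random walk to the origin. Then
$$\int\frac1{1-c}=1+r_d,\qquad\int\frac c{1-c}=\int\frac{c^2}{1-c}=r_d.$$
By Cauchy–Schwarz,
$$2d\,\Sigma^2\ge1-\Big(1-\frac1d\Big)\Big(r_d+\sqrt{r_d(1+r_d)}\Big).$$
The classical values $r_3<0.52$ and $r_d\le r_4<0.24$ for $d\ge4$ [F] make this positive.

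*Parts 1 and 2.* Write $Z=Z_L(m)=\sum_kN_km^{2k}$. A matching counted by $N_k$ misses $k$ even and $k$ odd sites. Marking one of each gives
$$\sum_kk^2N_km^{2k-2}=(V/2)^2\,\bar g_{L,m}Z.$$
Equivalently,
$$Z''+Z'/m=V^2\,\bar g_{L,m}\,Z.\tag{15}$$

Fix $0<\Sigma_-<\Sigma<\Sigma_+$. Since (14) holds along every sequence, there are $L_0$ and $m_0>0$ such that $\Sigma_-^2\le\bar g_{L,m}\le\Sigma_+^2$ for all $L\ge L_0$ and $0\le m\le m_0$.

Put $B_\pm(m)=I_0(mV\Sigma_\pm)$. Bessel's equation and (15) give
$$\big(m(Z'B_\pm-ZB_\pm')\big)'=mV^2(\bar g_{L,m}-\Sigma_\pm^2)ZB_\pm.$$
Integrating from zero, for $0<m\le m_0$,
$$\Sigma_-\frac{I_1}{I_0}(mV\Sigma_-)\le\frac{Z'}{VZ}\le\Sigma_+\frac{I_1}{I_0}(mV\Sigma_+).$$
The function $t\mapsto\log\frac{I_1}{I_0}(e^t)$ is uniformly continuous on $\mathbb R$. Letting $\Sigma_\pm\to\Sigma$ proves part 2.

A second integration gives $B_-(m)\le Z_L(m)/Z_L(0)\le B_+(m)$. This proves part 1 for real $z\ge0$. The coefficients of $Z_L$ are nonnegative, so the rescaled polynomials are locally bounded in $\mathbb C$. Vitali's theorem completes the proof. ∎
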